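# Probabilistically nilpotent groups of every class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite group in which $[x_1,\dots,x_{k+1}]=1$ holds with probability at least $\varepsilon$. We prove that $G$ has a normal subgroup $H$ of nilpotency class at most $2k$ such that $[G:H]$ and $|\gamma_{2k}(H)|$ are bounded in terms of $k$ and $\varepsilon$. The number $2k$ is optimal for every $k$. The theorem was previously known for $k=1$ (P. M. Neumann) and $k=2$ (Eberhard and Shumyatsky). We obtain the same conclusion for groups whose commutators of weight $k$ have boundedly many conjugates. We also answer a question of Martino, Tointon, Valiunas and Ventura on compact groups.

## 1. Introduction

For a finite group $G$, or more generally a compact Hausdorff group with normalized Haar measure, put
$$d_k(G)=\mathbb P\big([x_1,\dots,x_{k+1}]=1\big),$$
where the $x_i$ are independent random elements of $G$ and commutators are left-normed. The problem of describing the finite groups with $d_k(G)\ge\varepsilon$ was raised by Shalev [S], by Martino, Tointon, Valiunas and Ventura [MTVV, Question 1.10], and by Green (see [ES]).

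### Previously known results

* P. M. Neumann [N] proved that a finite group with $d_1(G)\ge\varepsilon$ has a normal subgroup $H$ with $[G:H]$ and $|H'|$ bounded in terms of $\varepsilon$.
* Eberhard and Shumyatsky [ES] proved that a finite group with $d_2(G)\ge\varepsilon$ has a subgroup $H$ of class at most $4$ with $[G:H]$ and $|\gamma_4(H)|$ bounded in terms of $\varepsilon$. They showed that $4$ is optimal. They left open the case $k\ge3$, which according to [DMS] "remains a mystery".
* For general $k$, Shalev [S] obtained a subgroup of class at most $k$ whose index is bounded in terms of $k$, $\varepsilon$ and the number of generators of $G$. The dependence on the number of generators cannot be removed [MTVV].
* Write $B_n(G)=\{g\in G:|g^G|\le n\}$. Suppose that all commutators $[x_1,\dots,x_k]$ lie in $B_n(G)S$, where $|S|\le s$. Detomi, Morigi and Shumyatsky [DMS] proved that $G$ has a nilpotent subgroup whose index and class are bounded in terms of $k,n,s$.
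* Question 1.20 of [MTVV] asks whether a compact group with $d_k(G)>0$ has an open nilpotent subgroup of class at most $k$. This was known for $k=1$ [HR], for $k=2$ [AM1], and for profinite groups [MTVV]. See [AM2] for further partial results.

### New results

Below, $k\ge 1$ and $C_k$ is a constant depending only on $k$.

**Theorem A.** *Let $G$ be a finite or compact group with $d_k(G)\ge\varepsilon>0$. Then $G$ has an open normal subgroup $H$ of nilpotency class at most $2k$ such that*
$$[G:H],\ |\gamma_{2k}(H)|\ \le\ \exp\big((2/\varepsilon)^{C_k}\big).$$

Neither occurrence of $2k$ can be lowered, whatever bounds are allowed.

**Theorem B.** *For each $k$ there are $\varepsilon_k>0$ and finite $2$-groups $G_n$ $(n\ge1)$ with $d_k(G_n)\ge\varepsilon_k$ and the following property. Every subgroup $H\le G_n$ of index $2^c$, where $2c<n$, has class exactly $2k$ and satisfies $|\gamma_{2k-1}(H)|\ge2^{n-c}$.*

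The next theorem makes the class in the result of [DMS] independent of $n$ and $s$. The case $S=\{1\}$ is the other problem left open in the introduction of [ES]. For $k\ge3$ we do not claim that $2k$ is optimal here.

**Theorem C.** *Let $G$ be any group in which every commutator $[x_1,\dots,x_k]$ lies in $B_n(G)S$, where $|S|\le s$. Then $G$ has a normal subgroup $H$ of class at most $2k$ such that*
$$[G:H],\ |\gamma_{2k}(H)|\le\exp\big((2ns)^{C_k}\big).$$

Finally, we answer Question 1.20 of [MTVV].

**Theorem D.** *A compact group with $d_k(G)>0$ has an open nilpotent subgroup of class at most $k$.*

### Method

Our starting point is the theorem of Acciarri and Shumyatsky [AS]: if every element of a subgroup $K\le G$ has at most $n$ conjugates in $G$, then $\langle K^G\rangle'$ has $n$-bounded order. Their proof, which develops an argument of Wiegold [W], chooses an element of $K$ whose centralizer has maximal index. It then uses the fact that products with this element still lie in $K$, and so obey the same bound. In this way a bound for each element becomes a single bound for the normal closure.

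Theorem 2.1 is a multilinear form of this idea. It replaces the single extremal element by a sequence of extremal elements and examines their product. We use it to show that if many commutators $[v,x]$ are close to being central of height $j$, then $v$ is close to being central of height $j+2$. Iteration produces the number $2k$. The proof uses neither the classification of finite simple groups nor the structure theory of biased multilinear maps used in [ES].

Two features of Section 2 have precedents. Induction on the number of unrestricted entries appears in [DMS], and multilinear properties of normal subgroups are treated abstractly in [KM].

### Notation

We write $[a,b]=a^{-1}b^{-1}ab$ and $[M,{}_jB]=[M,B,\dots,B]$, with $j$ copies of $B$. For normal subgroups $A,B$, the subgroup $[A,B]$ is normal and lies in $A\cap B$. Commutation distributes over products of normal subgroups. If all entries are normal, deleting one $Y_p$ from $[M,Y_1,\dots,Y_d]$ can only enlarge this subgroup.

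## 2. A uniformity theorem

Let $\Gamma_0$ be a normal subgroup of a group $\Gamma$, and let $\mathcal L$ be the set of normal subgroups of $\Gamma$ contained in $\Gamma_0$. Let $K$ be a group and let $d\ge2$. Suppose we are given a relation "$x$ *kills* $(Y_1,\dots,Y_d)$" between elements $x\in K$ and tuples in $\mathcal L^d$, with the following properties.

* **(K1)** The elements that kill a given tuple form a subgroup of $K$.
* **(K2)** If $x$ kills a tuple, then it kills every tuple obtained by shrinking the entries.
* **(K3)** If $x$ kills $(\dots,Y,\dots)$ and $(\dots,Y',\dots)$, where the other entries agree, then it kills $(\dots,YY',\dots)$.

Let $V\le U$ be members of $\mathcal L$. We call $(U,V)$ *$t$-good for $x$* if $x$ kills every tuple whose entries all lie in $U$ and, with at most $t$ exceptions, lie in $V$.

**Theorem 2.1.** *There is a constant $c=c(d)$ with the following property. Let $r\ge2$ be an integer. Suppose that for every $x\in K$ there is $V_x\in\mathcal L$ such that $[\Gamma_0:V_x]\le2^r$ and $(\Gamma_0,V_x)$ is $1$-good for $x$. Then there is $U\in\mathcal L$ with $[\Gamma_0:U]\le2^{r^c}$ such that every $x\in K$ kills $(U,\dots,U)$.*

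If $(U,V)$ is $d$-good for $x$, then $x$ kills $(U,\dots,U)$. So the theorem follows by applying the next lemma successively for $t=1,\dots,d-1$.

**Lemma 2.2.** *Let $1\le t<d$ and $U_0\in\mathcal L$. Suppose that for every $x\in K$ there is a $t$-good pair $(U_0,V_x)$ with $[U_0:V_x]\le2^r$. Put $r'=2dr^3$. Then there is $U\in\mathcal L$, of index at most $2^{r'}$ in $U_0$, such that every $x\in K$ has a $(t+1)$-good pair $(U,V'_x)$ with $[U:V_x']\le2^{r'}$.*

*Proof.* All subgroups of $\Gamma$ in this proof belong to $\mathcal L$. Put $N=dr+1$, so that $r^2N\le r'$ and $(N+1)r\le r'$.

For $U\le U_0$, call $x$ *bad for $U$* if it has no $(t+1)$-good pair $(U,V)$ with $[U:V]\le2^{r'}$. Let $\Omega(m)$ be the number of prime factors of $m$, counted with multiplicity, and put
$$\rho(U,x)=\Omega([U:U\cap V_x])\le r.$$
If $U'\le U\le U_0$, then:

1. $\rho(U',x)\le\rho(U,x)$, because $U'/(U'\cap V_x)$ embeds in $U/(U\cap V_x)$.
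2. If $x$ is bad for $U'$, then it is bad for $U$. Indeed, a $(t+1)$-good pair $(U,V)$ gives the $(t+1)$-good pair $(U',U'\cap V)$.
3. If $x$ is bad for $U$, then $\rho(U,x)\ge1$. Indeed, if $U\le V_x$, then $(U,U)$ is $(t+1)$-good for $x$.

**Step 1: extremal choices.** As long as there is a bad element for $U_{l-1}$, choose such an element $x_l$ with $\rho_l=\rho(U_{l-1},x_l)$ as large as possible, and put
$$U_l=U_{l-1}\cap V_{x_l}.$$
If the process stops at some $U_l$ with $l<rN$, then $[U_0:U_l]\le2^{r^2N}\le 2^{r'}$ and we are done. So assume that $x_1,\dots,x_{rN}$ are all defined. We derive a contradiction.

By (1)–(3), we have $r\ge\rho_1\ge\dots\ge\rho_{rN}\ge1$. Hence $\rho_{a+1}=\dots=\rho_{a+N}$ for some $a$. Call this common value $\rho$. Put
$$U=U_a,\qquad y_l=x_{a+l},\qquad W_l=U\cap V_{y_l}\quad(1\le l\le N),\qquad W=\bigcap_{l=1}^N W_l=U_{a+N}.$$
Every $y_l$ is bad for $U$. The maximality of $\rho_{a+1}$ therefore gives $\Omega([U:W_l])\le\rho$ for every $l$. On the other hand, $\Omega([U:W])=N\rho$. By Lagrange's theorem, the embedding
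$$U/W\longrightarrow\prod_{l=1}^N U/W_l$$
must be an isomorphism. Consequently the subgroups $D_l=\bigcap_{m\ne l}W_m$ satisfy
$$U=D_lW_l,\qquad D_l\le W_m\quad(m\ne l).\tag{2.1}$$

**Step 2: the product of the extremal elements.** Put $y=y_1\cdots y_N$ and $B=U\cap V_y$. Then $[U:B]\le2^r$.

For $I\subseteq\{1,\dots,N\}$ write $D_I=\prod_{l\in I}D_l$. A strictly increasing chain of subgroups between $B$ and $U$ has at most $r$ steps. So every $I$ has a subset $L$ with $|L|\le r$ and $BD_L=BD_I$.

Apply this observation $d$ times, each time to the set of indices not yet selected. We get pairwise disjoint, possibly empty, sets $L_1,\dots,L_d$ of size at most $r$. Since $N>dr$, some index $i$ belongs to none of them. By construction,
$$D_i\le BD_{L_p}\qquad(1\le p\le d).$$
Put $E_p=B\cap D_iD_{L_p}$. Then $D_i\le E_pD_{L_p}$ by Dedekind's law. Since $D_{L_p}\le W_i$, it follows from (2.1) that
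$$U=E_pW_i.\tag{2.2}$$
Also by (2.1),
$$E_p\le W_l\qquad\text{whenever }l\notin L_p\cup\{i\}.\tag{2.3}$$

**Step 3: the element $y_i$ is not bad.** Put $Z=W\cap B$, so that $[U:Z]\le2^{(N+1)r}\le2^{r'}$. We show that $(U,Z)$ is $(t+1)$-good for $y_i$.

Fix a set $P$ of $t+1$ positions. Let $\mathbf E$ be the tuple with entry $E_p$ at each $p\in P$ and entry $Z$ elsewhere. All its entries lie in $B\le V_y$, so $y$ kills $\mathbf E$.

Let $l\ne i$. Since the sets $L_p$ are disjoint, (2.3) shows that at most one entry of $\mathbf E$ fails to lie in $W_l$. As $t\ge1$, the element $y_l$ kills $\mathbf E$. Thus $\mathbf E$ is killed by $y_1\cdots y_N$ and by every $y_l$ with $l\ne i$. By (K1), it is killed by $y_i$.

Now replace $E_p$ by $W_i$ for all $p$ in some nonempty subset of $P$. At most $t$ entries of the resulting tuple fail to lie in $W_i$, so $y_i$ kills this tuple too. By (2.2) and repeated use of (K3), the element $y_i$ kills the tuple with entry $U$ at every position in $P$ and entry $Z$ elsewhere.

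Since $P$ was arbitrary, (K2) shows that $(U,Z)$ is $(t+1)$-good for $y_i$. This contradicts the fact that $y_i$ is bad for $U$. ∎

## 3. A BFC theorem for higher commutators

In this section $G$ is an arbitrary group, and $j\ge0$, $r\ge2$, $s\ge1$ are integers.

**Definition.** Let $M$ be a normal subgroup of $G$.

* $M$ has *type $(0,r)$* if it is generated by a conjugation-invariant subset of $G$ with at most $r$ elements.
* For $j\ge1$, $M$ has *type $(j,r)$* if there is $B\trianglelefteq G$ with $[G:B]\le2^r$ and $|[M,{}_jB]|\le2^r$.

An element $v$ has type $(j,r)$ if $\langle v^G\rangle$ does. These properties persist when $r$ is increased. An element with at most $r$ conjugates has type $(0,r)$.

**Lemma 3.1.**

*(a) If $M$ and $M_1$ have types $(j,r)$ and $(j,r_1)$, then $MM_1$ has type $(j,r+r_1)$.*

*(b) If $M$ has type $(j,r)$, then there is $B\trianglelefteq G$ with $[G:B]\le2^{2r^2}$ and $[M,{}_{j+1}B]=1$. If $j\ge1$, we may also require $|[M,{}_jB]|\le2^r$.*

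*Proof.* (a) For $j=0$, take the union of the generating sets. For $j\ge1$, intersect the two subgroups provided by the definition.

(b) For $j=0$, take $B=C_G(M)$, which has index at most $r!$. For $j\ge1$, let $B_0$ be provided by the definition and put $F=[M,{}_jB_0]$. The group $F$ has order at most $2^r$, so it is generated by at most $r$ elements and $|\operatorname{Aut}F|\le2^{r^2}$. Take $B=B_0\cap C_G(F)$. ∎

Call $X\subseteq G$ *$s$-large* if, for any $g_0,\dots,g_s\in G$, there are $a\ne b$ with $g_aX\cap g_bX\neq\emptyset$. A set containing an $s$-large set is $s$-large. The next lemma is standard; compare [E, Lemma 2.1].

**Lemma 3.2.** *If $1\in X=X^{-1}$ and $X$ is $s$-large, then $\langle X\rangle$ has index at most $s$, and each of its elements is a product of $3s$ elements of $X$.*

*Proof.* Representatives of $s+1$ different left cosets of $\langle X\rangle$ would give disjoint translates of $X$. This proves the first assertion.

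Suppose that some element of $\langle X\rangle$ has $X$-length at least $3s$. Initial segments of a shortest word for it give elements $g_a$ of length $3a$ for $0\le a\le s$. The elements of $g_aX$ have length between $3a-1$ and $3a+1$. So these translates are disjoint, a contradiction. ∎

A family $(M_x)_{x\in G}$ of normal subgroups is *subadditive* if
$$M_1=1,\qquad M_{x^{-1}}=M_x,\qquad M_{xy}\le M_xM_y.$$
One example is $M_x=\langle x^G\rangle$. Another is $M_x=\langle[v,x]^G\rangle$ for a fixed $v$, since $[v,xy]=[v,y][v,x]^y$.

**Proposition 3.3.** *Let $(M_x)$ be subadditive, and suppose that*
$$X=\{x\in G: M_x\text{ has type }(j,r)\}$$
*is $s$-large. Then $K=\langle X\rangle$ has index at most $s$, and $M=\prod_{x\in K}M_x$ has type $(j+1,(rs)^c)$, where $c$ depends only on $j$.*

*Proof.* The set $X$ is symmetric and contains $1$, so Lemma 3.2 applies. Put $R=3sr$. By Lemmas 3.2 and 3.1(a), for every $x\in K$ there is a normal subgroup $F_x$ of type $(j,R)$ with
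$$M_x\le F_x\le M.$$
Let $B_x$ be the subgroup given by Lemma 3.1(b) for $F_x$. Thus $[G:B_x]\le 2^{2R^2}$ and $[F_x,{}_{j+1}B_x]=1$.

We apply Theorem 2.1 twice, both times with $d=j+2$. The constants $c_1,c_2$ below depend only on $j$.

**First application.** Take $\Gamma=\Gamma_0=G$. Say that $x\in K$ kills $(Y_1,\dots,Y_{j+2})$ if
$$[M_x,Y_1,\dots,Y_{j+2}]=1.$$
Conditions (K1)–(K3) follow from subadditivity and distributivity. The pair $(G,B_x)$ is $1$-good for $x$, as we see by deleting the exceptional entry. Theorem 2.1 gives $U\trianglelefteq G$ with
$$[G:U]\le2^{R^{c_1}},\qquad[M,{}_{j+2}U]=1.$$
Therefore $A=[M,{}_{j+1}U]$ lies in the centre of $U$. In particular, $A$ is abelian.

**Claim.** For each $x\in K$ there is a subgroup $A_x\le A$ of order at most $2^{R^2}$ such that
$$[M_x,Y_1,\dots,Y_{j+1}]\le A_x$$
whenever the $Y_p\trianglelefteq G$ all lie in $U$ and, with at most one exception, lie in $B_x$.

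For $j\ge1$, take $A_x=A\cap[F_x,{}_jB_x]$ and again delete the exceptional entry.

For $j=0$, let $T$ be a conjugation-invariant generating set of $F_x$ with $|T|\le R$. For $f\in T$, the map $u\mapsto[f,u]$ is a homomorphism $U\to A$, because $A=[M,U]$ is central in $U$. Its image lies in $f^{-1}T$, so has order at most $R$. Let $A_x$ be the product of these images. It is normal in $G$ and has order at most $R^R\le 2^{R^2}$. Modulo $A_x$, every element of $T$ centralizes $U$, so $[F_x,U]\le A_x$. This proves the claim.

**Second application.** Let $A^*=\operatorname{Hom}(A,\mathbb Q/\mathbb Z)$. Take
$$\Gamma=G\times A^*,\qquad\Gamma_0=U\times A^*,$$
and let $\pi:\Gamma\to G$ and $\sigma:\Gamma\to A^*$ be the projections. Now say that $x\in K$ kills $(Y_1,\dots,Y_{j+2})$ if every character in $\sigma(Y_{j+2})$ vanishes on
$$[M_x,\pi(Y_1),\dots,\pi(Y_{j+1})].\tag{3.1}$$
This makes sense because (3.1) is a subgroup of $A$. Projections preserve normality and products, so (K1)–(K3) hold.

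Let $A_x^\perp\le A^*$ be the annihilator of $A_x$, and put
$$V_x=(U\cap B_x)\times A_x^\perp.$$
Then $[\Gamma_0:V_x]\le2^{3R^2}$. We check that $(\Gamma_0,V_x)$ is $1$-good for $x$. If the first $j+1$ entries lie in $V_x$, then (3.1) is trivial. If the exceptional entry is among the first $j+1$, then (3.1) lies in $A_x$ by the claim, while $\sigma(Y_{j+2})\le A_x^\perp$.

Theorem 2.1 gives $Y\trianglelefteq\Gamma$, of index at most $2^{R^{c_2}}$ in $\Gamma_0$, such that every $x\in K$ kills $(Y,\dots,Y)$. Put $B=\pi(Y)$ and $\Lambda=\sigma(Y)$. Then $B\trianglelefteq G$ and
$$[U:B],\ [A^*:\Lambda]\le2^{R^{c_2}}.$$
Every character in $\Lambda$ vanishes on $[M,{}_{j+1}B]=\prod_{x\in K}[M_x,{}_{j+1}B]$. Since $A^*$ separates the points of $A$, evaluation embeds $[M,{}_{j+1}B]$ in $\operatorname{Hom}(A^*/\Lambda,\mathbb Q/\mathbb Z)$. Hence
$$|[M,{}_{j+1}B]|\le2^{R^{c_2}},\qquad [G:B]\le2^{R^{c_1}+R^{c_2}}.$$
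As $R=3rs$ and $rs\ge2$, the proposition follows. ∎

**Corollary 3.4.** *There is a constant $c$, depending only on $j$, such that the following hold.*

*(a) Let $v\in G$. If $\{x:[v,x]\text{ has type }(j,r)\}$ is $s$-large, then $v$ has type $(j+2,(rs)^c)$.*

*(b) If the set of elements of type $(j,r)$ is $s$-large, then $G$ has a normal subgroup $H$ of class at most $j+2$ with $[G:H],\ |\gamma_{j+2}(H)|\le2^{(rs)^c}$.*

*Proof.* Apply Proposition 3.3 with $M_x=\langle[v,x]^G\rangle$ in case (a), and with $M_x=\langle x^G\rangle$ in case (b). We obtain $K$ of index at most $s$, and $M$ of type $(j+1,q)$, where $q=(rs)^{c'}$ and $c'$ depends only on $j$. By Lemma 3.1(b), there is $B\trianglelefteq G$ with
$$[G:B]\le2^{2q^2},\qquad|[M,{}_{j+1}B]|\le2^q,\qquad[M,{}_{j+2}B]=1.$$
Let $H$ be the intersection of $B$ with the normal core of $K$. Then $[G:H]\le s!\,2^{2q^2}\le 2^{s^2+2q^2}$.

(a) Modulo $M$, the element $v$ centralizes the normal subgroup $H$, and hence so do its conjugates. Thus $[\langle v^G\rangle,H]\le M$, which gives $[\langle v^G\rangle,{}_{j+2}H]\le[M,{}_{j+1}B]$.

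(b) Here $H\le K\le M$. Therefore $\gamma_{j+2}(H)\le[M,{}_{j+1}B]$ and $\gamma_{j+3}(H)=1$. ∎

## 4. Proofs of Theorems A and C

**Proof of Theorem A.** We apply Section 3 to $G$ as an abstract group. Let $\mu$ be Haar measure. A set of measure at least $\eta>0$ is $\lfloor1/\eta\rfloor$-large.

For $i\ge1$, put
$$\varphi_i(v)=\mathbb P([v,x_1,\dots,x_i]=1).$$
This function is upper semicontinuous, since it gives the measures of the sections of a closed subset of $G^{i+1}$. By Fubini's theorem,
$$\varphi_{i+1}(v)=\int\varphi_i([v,x])\,d\mu(x),\qquad d_k(G)=\int\varphi_k(x)\,d\mu(x).$$

We claim that there are constants $a_i$ such that, for all $\delta\in(0,1]$,
$$\varphi_i(v)\ge\delta\quad\Longrightarrow\quad v\text{ has type }(2i-2,r)\text{ for some }r\le(2/\delta)^{a_i}.\tag{4.1}$$
For $i=1$, the hypothesis says that $\mu(C_G(v))\ge\delta$. So $v$ has at most $1/\delta$ conjugates, and (4.1) holds with $a_1=1$.

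Suppose that (4.1) holds for $i$, and let $\varphi_{i+1}(v)\ge\delta$. We average as in [N]. The set
$$\{x:\varphi_i([v,x])\ge\delta/2\}$$
has measure at least $\delta/2$, so it is $\lfloor2/\delta\rfloor$-large. For every $x$ in this set, $[v,x]$ has type $(2i-2,\lfloor(4/\delta)^{a_i}\rfloor)$. Corollary 3.4(a) now gives (4.1) for $i+1$.

Since $d_k(G)\ge\varepsilon$, the set $\{x:\varphi_k(x)\ge\varepsilon/2\}$ has measure at least $\varepsilon/2$. Apply (4.1) and Corollary 3.4(b) with $j=2k-2$. We obtain a normal subgroup $H$ of class at most $2k$ that satisfies the required bounds.

Finally, replace $H$ by its closure. The closure has finite index, so it is open. By continuity, it has class at most $2k$, and its commutators of weight $2k$ lie in the finite group $\gamma_{2k}(H)$. ∎

**Proof of Theorem C.** Put $r=2n^2$. Every element of $B_{n^2}(G)$ has type $(0,r)$.

Suppose first that $k=1$. Given $g_0,\dots,g_s$, two of their inverses, say $g_a^{-1}$ and $g_b^{-1}$, lie in the same set $B_n(G)t$ with $t\in S$. Then $g_a^{-1}g_b\in B_{n^2}(G)$. So $B_{n^2}(G)$ is $s$-large, and Corollary 3.4(b) applies.

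Now let $k\ge2$, and let $v=[x_1,\dots,x_{k-1}]$. We show that
$$X=\{x:[v,x]\in B_{n^2}(G)\}$$
is $s$-large. Given $g_0,\dots,g_s$, choose $a\ne b$ such that $[v,g_a^{-1}]$ and $[v,g_b^{-1}]$ lie in the same set $B_n(G)t$. Then
$$[v,g_a^{-1}g_b]^{g_b^{-1}}=[v,g_b^{-1}]^{-1}[v,g_a^{-1}]\in B_{n^2}(G).$$
Hence $g_b\in g_aX\cap g_bX$, as required.

By Corollary 3.4(a), every left-normed commutator of weight $k-1$ has type $(2,(2ns)^{b_1})$, where $b_1$ is an absolute constant. The set $G$ is $1$-large. So repeated use of Corollary 3.4(a) shows that, for $1\le i\le k-1$, every left-normed commutator of weight $k-i$ has type $(2i,(2ns)^{b_i})$, with $b_i$ depending only on $i$.

In particular, every element of $G$ has type $(2k-2,(2ns)^{b_{k-1}})$. Corollary 3.4(b) completes the proof. ∎

## 5. Sharpness: proof of Theorem B

Consider block matrices over $\mathbb F_2$ with block rows and columns indexed by $0,1,\dots,2k$. Even indices have size $1$ and odd indices have size $n$. Write $a(p,q)$ for the $(p,q)$ block of $a$. Let $J_m$ consist of the matrices with $a(p,q)=0$ whenever $q-p<m$. Then $J_lJ_m\subseteq J_{l+m}$ and $J_{2k+1}=0$. Hence
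$$G_n=1+J_1$$
is a $2$-group of class at most $2k$.

**The probability.** Choose $a_1,\dots,a_{k+1}\in J_1$ independently and uniformly. Call an expression
$$a_{i_1}(p_0,p_1)\,a_{i_2}(p_1,p_2)\cdots a_{i_m}(p_{m-1},p_m)$$
*primitive* if $m\ge1$, $p_0<\dots<p_m$, the indices $p_0,p_m$ are even, and all the intermediate $p$'s are odd. Repetitions among $i_1,\dots,i_m$ are allowed. A primitive expression is a scalar, and the number $D$ of primitive expressions depends only on $k$.

Condition on all blocks of the $a_i$ that have odd column index. This fixes every factor of a primitive expression except the last. So each primitive expression becomes a linear form in the remaining entries. It follows that all of them vanish with probability at least $2^{-D}$.

Suppose that they all vanish. Consider a product of $k+1$ of the matrices $a_i$, with repetitions allowed. Each of its blocks is a sum of terms indexed by chains $p_0<\dots<p_{k+1}$. There are only $k$ odd indices, so each chain contains at least two even indices. Every term therefore contains a primitive expression as a factor, and is zero.

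Thus the non-unital ring $R$ generated by the $a_i$ satisfies $R^{k+1}=0$. The group $1+R$ has class at most $k$, so $[1+a_1,\dots,1+a_{k+1}]=1$. We conclude that
$$d_k(G_n)\ge\varepsilon_k:=2^{-D}.$$

**The subgroups.** Let $H\le G_n$ have index $2^c$, where $2c<n$. We have
$$G_n/(1+J_2)\cong E_1\oplus\dots\oplus E_{2k},$$
where $E_p\cong\mathbb F_2^n$ consists of the matrices supported on block $(p-1,p)$. Let $W_p$ be the intersection of $E_p$ with the image of $H$. Then $\dim W_p\ge n-c$.

Given $w_p\in W_p$, choose $h_p\in H$ with $h_p\equiv1+w_p\pmod{J_2}$. For $a\in J_{m-1}$ and $b\in J_1$ we have $[1+a,1+b]\equiv1+ab-ba\pmod{J_{m+1}}$. Since $w_mw_1=0$, induction gives
$$[h_1,\dots,h_m]\equiv1+w_1\cdots w_m\pmod{J_{m+1}}\qquad(1\le m\le2k).\tag{5.1}$$

Multiplication $E_{2i-1}\times E_{2i}\to\mathbb F_2$ is the nondegenerate pairing of rows with columns. As $2(n-c)>n$, for each $i$ we can choose $w_{2i-1}\in W_{2i-1}$ and $w_{2i}\in W_{2i}$ with pairing $1$. Then $w_1\cdots w_{2k}\ne0$, so $\gamma_{2k}(H)\ne1$ by (5.1).

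Now keep $w_1,\dots,w_{2k-2}$ fixed and let $w_{2k-1}$ range over $W_{2k-1}$. The products $w_1\cdots w_{2k-1}$ are pairwise distinct. So (5.1) gives $|\gamma_{2k-1}(H)|\ge2^{n-c}$. ∎

## 6. Compact groups: proof of Theorem D

Let $G^0$ be the identity component of $G$. By Theorem A, $G$ has an open normal nilpotent subgroup $H$, and necessarily $G^0\le H$. We use $H$ to reduce to a density argument of the kind used for profinite groups in [AM2].

**Step 1: $G^0$ is central in $H$.** A compact connected nilpotent group is abelian. So $G^0$ is abelian, and its Pontryagin dual is discrete and torsion-free. The compact group $H$ acts continuously on this dual, so its orbits are finite. Every $h\in H$ acts unipotently, because $[G^0,{}_{2k}H]=1$.

Each orbit generates a free abelian group of finite rank. On this group, $h$ is both unipotent and of finite order, so it acts trivially. Hence $H$ centralizes $G^0$.

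**Step 2: a coset consisting mostly of solutions.** Put $w(\mathbf x)=[x_1,\dots,x_{k+1}]$ and $T=(G^0)^{k+1}$. Let $\mu$ now denote Haar measure on $G^{k+1}$. Choose a coset $Q$ of $H^{k+1}$ such that the closed set
$$\Sigma=\{\mathbf x\in Q:w(\mathbf x)=1\}$$
has positive measure.

For $\mathbf x\in Q$ and $\mathbf z\in T$, collecting terms gives
$$w(\mathbf x\mathbf z)=w(\mathbf x)\theta(\mathbf z),$$
where $\theta(\mathbf z)$ is a product of conjugates of the $z_i^{\pm1}$ by words in $\mathbf x$. By Step 1, $\theta:T\to G^0$ is a continuous homomorphism that depends only on $Q$.

By Fubini's theorem, for some $\mathbf x\in Q$ the set $\{\mathbf z\in T:\mathbf x\mathbf z\in\Sigma\}$ has positive measure in $T$. This set is a coset of $\ker\theta$, so $\ker\theta$ is open in $T$. Since $T$ is connected, $\theta$ is trivial. Hence $\Sigma T=\Sigma$.

The open normal subgroups $N$ of $G$ intersect in $G^0$. By compactness, $\Sigma$ is the intersection of the downward directed family of closed sets $\Sigma N^{k+1}$. By compactness and regularity of Haar measure, there is such an $N$ with
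$$\mu(\Sigma)>(1-2^{-k-1})\,\mu(\Sigma N^{k+1}).$$
So there is a coset $g_1N\times\dots\times g_{k+1}N$ on which $w\ne1$ has probability less than $2^{-k-1}$.

**Step 3: $N$ has class at most $k$.** Define closed normal subgroups of $G$ by
$$Z_0=1,\qquad Z_{i+1}=\{g\in G:[g,N]\le Z_i\}.$$
Suppose that $\gamma_{k+1}(N)\ne1$, so that $N\not\le Z_k$. Choose $x_i\in g_iN$ independently and uniformly.

A closed subgroup that does not contain $N$ meets any coset of $N$ in a set of relative measure at most $1/2$. Thus $x_1\notin Z_k$ with probability at least $1/2$.

If $v\notin Z_{i+1}$, then $\{x:[v,x]\in Z_i\}$ is a closed subgroup that does not contain $N$. So $[v,x]\notin Z_i$ with probability at least $1/2$ when $x$ is uniform in any coset of $N$.

Applying this successively to $x_2,\dots,x_{k+1}$, we find that $w(\mathbf x)\ne1$ with probability at least $2^{-k-1}$. This contradicts Step 2. Hence $\gamma_{k+1}(N)=1$. ∎
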